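\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\Ga}{\Gamma}\newcommand{\ga}{\gamma}\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\br}{\boldsymbol r}\newcommand{\sv}{\mathsf v}\newcommand{\sH}{\mathsf H}\newcommand{\sd}{\mathsf d}\newcommand{\n}{\mathrm n}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Multiple correlations for arbitrary geometric actions]{Multiple correlations of spectra\\ for arbitrary geometric actions of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
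\begin{abstract}
We prove a correlation theorem for the length spectra of finitely many geometric actions of a torsion-free hyperbolic group, with no assumption of curvature or regularity. It applies to every proper vector-valued function which is additive up to a bounded error along geodesics. In each interior direction of the limit cone, the count follows the law $e^{\delta T}/T^{(d+1)/2}$ known for Anosov representations, and one closed subgroup of $\R^d$ accounts for all arithmetic effects. Examples include nonpositively curved and flat metrics, word metrics, arbitrary Riemannian metrics, homology classes and quasimorphisms. In place of a spectral gap, we use a summability theorem for quasi-Bernoulli measures and a closing lemma which recovers exact periods from data known only up to a bounded error.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the joint distribution of the length spectra of several actions of one group. Throughout, $\Ga$ is a torsion-free non-cyclic hyperbolic group and $[\Ga]$ is its set of conjugacy classes. A \emph{geometric action} is a proper cocompact isometric action on a proper geodesic space $(X,d_X)$ with a base point $o$. Its length function is $\ell_X(\ga)=\lim d_X(o,\ga^no)/n$.

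The model case is a closed surface with two distinct marked hyperbolic structures. Schwartz and Sharp \cite{SS} found that the number of closed curves having both lengths in $[T,T+\e]$ is asymptotic to $c\,e^{\delta T}/T^{3/2}$. Chow and Oh \cite{CO23,CO24} obtained the law $c\,e^{\delta T}/T^{(d+1)/2}$ for $d$ Anosov representations, together with a companion law for Cartan projections. We show that these laws belong to coarse geometry. We state three special cases first.

\subsection*{Nonpositively curved metrics}
The following applies, for instance, to Riemannian metrics of nonpositive curvature on a closed surface, and to flat metrics with cone angles at least $2\pi$.

\begin{theorem}[Multiple correlations of CAT(0) spectra]\label{t:cat}
Let $\Ga$ be one-ended and act geometrically on CAT(0) spaces $X_1,\dots,X_d$ with linearly independent length functions. Let $\br=(r_1,\dots,r_d)$ be an interior vector of the convex cone spanned by the vectors $(\ell_{X_i}(\ga))_i$. There exist $\delta,c'>0$ such that for any $\e_1,\dots,\e_d>0$ and some $c>0$, as $T\to\infty$,
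\begin{align*}
\#\{[\ga]: r_iT\le \ell_{X_i}(\ga)\le r_iT+\e_i\text{ for all }i\}&\sim c\,\frac{e^{\delta T}}{T^{(d+1)/2}},\\
\#\{\ga: r_iT\le d_{X_i}(o,\ga o)\le r_iT+\e_i\text{ for all }i\}&\sim c'c\,\frac{e^{\delta T}}{T^{(d-1)/2}}.
\end{align*}
\end{theorem}

\subsection*{Arbitrary geometric actions}
In general the lengths may lie in a lattice, as they do for word metrics. Nevertheless the order of magnitude is always the same.

\begin{theorem}[Correlations of arbitrary actions]\label{t:any}
Let $\Ga$ act geometrically on $X$ and $Y$, and let $\inf\ell_Y/\ell_X<r<\sup\ell_Y/\ell_X$. There exists $\delta>0$ such that for every $\e>0$, as $T\to\infty$,
$$\#\{[\ga]:\ell_X(\ga)\le T,\ |\ell_Y(\ga)-r\ell_X(\ga)|\le\e\}\asymp \frac{e^{\delta T}}{T^{3/2}}.$$
\end{theorem}

For word metrics and cubulations, Cantrell and Reyes \cite{CR} determined the exponential rate of such counts.

\subsection*{Homology classes and quasimorphisms}
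For hyperbolic manifolds, the next theorem goes back to Phillips--Sarnak \cite{PS} and Katsuda--Sunada \cite{KS}, and its last assertion to Rees \cite{Rees}. Here it covers every Riemannian or Finsler metric on a closed manifold with fundamental group $\Ga$.

\begin{theorem}[Counting under cohomological constraints]\label{t:hom}
Let $\Ga$ act geometrically on $X$ with growth rate $h_X$.
\begin{enumerate}
\item If $q_1,\dots,q_b$ are linearly independent homogeneous quasimorphisms and $\e>0$, then
$$\#\{[\ga]:\ell_X(\ga)\le T,\ |q_i(\ga)|\le\e\text{ for all }i\}\asymp e^{h_XT}/T^{1+b/2}.$$
\item If $\pi:\Ga\to\Z^b$ is a surjective homomorphism, the number of classes with $\ell_X\le T$ in any given fiber of $\pi$ has the same order, and
$$\#\{\ga\in\ker\pi:d_X(o,\ga o)\le T\}\asymp e^{h_XT}/T^{b/2}.$$
In particular, $\ker\pi$ is of divergence type if and only if $b\le2$.
\end{enumerate}
\end{theorem}

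\subsection*{Multiple correlations of quasi-additive spectra}
Fix a word length $|\cdot|$. A product $x_1\cdots x_k$ is \emph{$D$-straight} if $|x_1\cdots x_k|\ge\sum|x_i|-D$. A map $\Phi:\Ga\to\R^d$ is \emph{quasi-additive} if, for each $D$, the quantity $\Phi(xy)-\Phi(x)-\Phi(y)$ is bounded on $D$-straight products. Its coordinates are the hyperbolic metric potentials of \cite{CRS}. Displacement functions of geometric actions, Green metrics, quasimorphisms and Cartan projections of Borel Anosov representations are all quasi-additive. The \emph{period}
$$\ell(\ga)=\lim_{n\to\infty}\Phi(\ga^n)/n$$
exists and depends only on $[\ga]$. We assume that $\ell(\Ga)$ spans $\R^d$, and that $\Phi$ is \emph{proper}: $\psi_0(\Phi(\ga))\ge|\ga|-C$ for some linear form $\psi_0$. The \emph{limit cone} $\cL$ is the closed convex cone spanned by $\ell(\Ga)$.

We say that $\Phi$ has the \emph{Walters property} if, for each $D$,
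\begin{equation}\label{walters}
\Phi(xyz)+\Phi(y)-\Phi(xy)-\Phi(yz)\to0\quad\text{as }|y|\to\infty,
\end{equation}
uniformly over $D$-straight products $xyz$. No rate is required, and we assume this property only where it is stated. Our main result is as follows.

\begin{theorem}[Multiple correlations of quasi-additive spectra]\label{t:main}
For every $\br\in\operatorname{int}\cL$ there exist a linear form $\psi$ with $\delta:=\psi(\br)>0$, a closed cocompact subgroup $\sH<\R^d$ and a constant $c>0$ with the following properties as $T\to\infty$.
\begin{enumerate}
\item Let $m$ be the Haar measure on $\sH$ of covolume one. For $f\in C_c(\R^d)$,
$$\sum_{[\ga]\in[\Ga]}f(\ell(\ga)-T\br)=c\,\frac{e^{\delta T}}{T^{(d+1)/2}}\Big(\int_{\sH}(fe^{\psi})(y-T\br)\,dm(y)+o(1)\Big).$$
\item For all large $R$, we have $\#\{\ga:\|\Phi(\ga)-T\br\|\le R\}\asymp e^{\delta T}/T^{(d-1)/2}$. If $\Phi$ has the Walters property and $\sH=\R^d$, there is $c'>0$ such that for $f\in C_c(\R^d)$,
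$$\sum_{\ga\in\Ga}f(\Phi(\ga)-T\br)=c'c\,\frac{e^{\delta T}}{T^{(d-1)/2}}\Big(\int_{\R^d}fe^\psi+o(1)\Big).$$
\item $\sH$ is contained in the closed subgroup generated by $\ell(\Ga)$, with equality if $\Phi$ has the Walters property. If, in addition to that property, $\Ga$ is one-ended and $\ell(\ga^{-1})=\ell(\ga)$ for all $\ga$, then $\sH=\R^d$.
\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The first assertion of (2) is optimal in general, since any bounded function may be added to $\Phi$.
\item The inclusion in (3) can be strict. On the free group $\langle a,b\rangle$, charge $\lceil\sqrt2|n|\rceil$ for each syllable $a^n$ and $|n|$ for each syllable $b^n$. The periods generate a dense subgroup of $\R$, but only the powers of $a$ have non-integral periods, so $\sH\subset\Z$.
\item For a projective Anosov representation $\rho$, the function $\log\|\rho(\cdot)\|$ has the Walters property. Indeed $\rho(y)/\|\rho(y)\|$ approaches the matrices $Y$ of rank one, and these satisfy $\|XYZ\|\|Y\|=\|XY\|\|YZ\|$. By Benoist's density theorem \cite{Ben}, Theorem \ref{t:main} therefore contains both asymptotics of \cite{CO24} for torsion-free groups, without the holonomy condition. We treat neither holonomies nor error terms.
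\end{itemize}
\end{remark}

\subsection*{Comparison with earlier work}
The correlation asymptotics known to us rely on H\"older potentials and the spectra of their transfer operators. Besides the papers above, this applies to Lalley's theorem \cite{Lal}, to Hitchin representations \cite{DM}, to Green metrics \cite{Can} and to strongly hyperbolic currents \cite{JM}. For general quasi-additive functions, it is known that Manhattan manifolds are $C^1$ and strictly convex \cite{CT,CRS}. Central limit theorems for quasimorphisms are known relative to Markov measures \cite{CF,CRH}.

Two difficulties separate those results from Theorem \ref{t:main}. First, the measure which governs the direction $\br$ is only quasi-Bernoulli, so even the linear growth of the variance needs a proof. Second, $\Phi$ is additive only up to a bounded error, and that error is larger than the window in which we count.

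\subsection*{Outline of the proof of Theorem \ref{t:main}}
We code almost all conjugacy classes bijectively by cyclic words in a countable alphabet, adapting the nice sets of Rivera-Letelier \cite{RL}. The words carry a quasi-Bernoulli measure.

To overcome the first difficulty, we show that the correlations of this measure are summable along geometric scales. Any correlation at a given scale can be used to improve the choice of a point at which to cut a word, and the total improvement is bounded. This telescoping is in the spirit of Dekking--Host \cite{DH} and Bradley \cite{Bra}. The central limit theorem follows as in Ibragimov \cite{Ibr}.

For the second, we replace $\Phi$ by an averaged representative, similar to the harmonic representatives of \cite{BjH}, whose defect nearly attains both its supremum and its infimum inside a typical word. Cutting at these two kinds of places gives matching upper and lower bounds for the period. The period of a cyclic word thus becomes a sum over three conditionally independent blocks, with errors that each ignore one block. As in the ternary circle method, Parseval's identity handles two blocks, and qualitative Fourier decay suffices for the third.

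\subsection*{Organization}
\begin{itemize}
\item Section \ref{s:pre} chooses $\psi$ and proves a growth gap.
\item Section \ref{s:code} constructs the coding and the measure.
\item Section \ref{s:clt} proves summability and the central limit theorem.
\item Sections \ref{s:close} and \ref{s:llt} prove the closing lemma and the local limit theorem.
\item Section \ref{s:count} deduces the theorems stated above.
\end{itemize}

\section{Preliminaries on quasi-additive functions}\label{s:pre}
Fix $\Phi$ and $\br$ as in Theorem \ref{t:main}. We write $\phi\Phi$ for $\phi\circ\Phi$, and $C,c$ for positive constants which may change from line to line. Standard hyperbolic geometry \cite{BH} is used without comment. Note that $c|\ga|-C\le\|\Phi(\ga)\|\le C|\ga|+C$.

Each $\ga\ne1$ has fixed points $\ga^\pm\in\partial\Ga$, and an \emph{axis} is a geodesic from $\ga^-$ to $\ga^+$. We call $\ga$ \emph{$D$-reduced} if an axis passes within $D$ of $1$. Every nontrivial class contains a $0$-reduced element. If $\ga$ is $D$-reduced, the products $\ga^m\cdot\ga^n$ with $m,n\ge0$ are uniformly straight, so
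\begin{equation}\label{red}\|\ell(\ga)-\Phi(\ga)\|\le C_D.\end{equation}
By \cite[Lemma 2.4]{GMM}, for all $x,y\in\Ga$ there is $f\in\Ga$ with
\begin{equation}\label{ext}|f|\le C\quad\text{and}\quad|xfy|\ge|x|+|y|.\end{equation}

\subsection*{The critical form}
For a linear form $\phi$, put $Z_n(\phi)=\sum_{|\ga|=n}e^{-\phi\Phi(\ga)}$. Cutting geodesics gives $Z_{m+n}\le CZ_mZ_n$. By \eqref{ext}, $Z_mZ_n\le C\sum_{0\le j\le C}Z_{m+n+j}\le CZ_{m+n}$. Hence $Z_n(\phi)\asymp e^{nP(\phi)}$ for a finite convex function $P$.

The closed convex set $\mathcal D=\{P\le0\}$ contains large multiples of $\psi_0$ and does not contain $0$. If $\phi\in\mathcal D$, then $\phi\Phi$ is bounded below, so $\phi\ge0$ on $\cL$. Since $\br$ is interior to $\cL$, the function $\phi\mapsto\phi(\br)$ is proper and positive on $\mathcal D$. We fix a minimizer $\psi$. Thus
\begin{equation}\label{crit}
\delta=\psi(\br)=\min_{\phi\in\mathcal D}\phi(\br)>0,\qquad P(\psi)=0,\qquad Z_n(\psi)\asymp1.
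\end{equation}

\subsection*{A growth gap}
The following is a weighted form of a familiar argument for growth tightness; see \cite{AL}.

\begin{lemma}\label{l:gap}
There is $D_1$ with the following property. For $g\in\Ga$, let $\cN_g$ be the set of elements with no $D_1$-straight factorization $y\cdot g\cdot z$. Then $\sum_{\ga\in\cN_g}e^{-\psi\Phi(\ga)+\epsilon|\ga|}<\infty$ for some $\epsilon=\epsilon(g)>0$.
\end{lemma}
\begin{proof}
Let $W_n$ be the sum of $e^{-\psi\Phi}$ over the elements of $\cN_g$ of length $n$. If an element of $\cN_g$ is cut along a geodesic, both pieces lie in $\cN_g$. So $W_{m+n}\le CW_mW_n$, and it suffices to prove $W_n\to0$.

For $x,y\in\cN_g$ with $|x|+|y|=n$, apply \eqref{ext} twice to form $\ga=xfgf'y$. This product is straight, uniformly in $g$. Suppose $\ga$ also arises from $(x',y')$ with $|x'|\ge|x|+|g|+C$. Then $x'$ lies near a geodesic to $\ga$, beyond $xfg$. Hence $x'=(xf)\cdot g\cdot z$ is $D_1$-straight for a constant $D_1$ independent of $g$. With this choice of $D_1$ we contradict $x'\in\cN_g$. So $(x,y)\mapsto\ga$ has fibers of size bounded in terms of $g$, and
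$$nW_n\le C\sum_{i+j=n}W_iW_j\le C_g\sum_{0\le j\le |g|+C}Z_{n+j}(\psi)\le C'_g.\qedhere$$
\end{proof}

\section{A free semigroup of returns}\label{s:code}
Give $\overline\Ga=\Ga\cup\partial\Ga$ a metric with $\sd(z,z')\asymp e^{-\alpha(z|z')}$ for $z\neq z'$, where $(\cdot|\cdot)$ is the Gromov product at $1$. Choose distinct points $z_\pm\in\partial\Ga$ fixed by no nontrivial element. Put $V^\pm=B(z_\pm,4\e_0)$ with $\e_0$ small, and $V=V^-\times V^+$. An element $h$ is a \emph{visit} of a pair $p\in\overline\Ga\times\overline\Ga$ to $V$ if $h^{-1}p\in V$.

There is $D_0$, independent of $\e_0$, such that any geodesic joining the points of $p$ passes within $D_0$ of each visit. If $h\ne h'$ are visits of one pair, then $h^{-1}h'V^+$ meets $V^+$. Hence $|h^{-1}h'|\ge L$, where $L\to\infty$ as $\e_0\to0$. So the visits are ordered along the geodesic.

Call $h$ \emph{forward} if $1$ and $h$ are visits of some pair, in this order. Then $(h|z_+)$ is large, so the order is the same for every such pair. Moreover $(h^{-1}|z)\le C$ for $z\in V^+$, and $(h|z)\le C$ for $z\in V^-$. Therefore $h$ on $V^+$, and $h^{-1}$ on $V^-$, are Lipschitz with constant $\lambda(h)=C_0e^{-\alpha|h|}$, where $C_0$ is independent of $\e_0$. We take $\e_0$ so small that $\lambda(h)\le1/16$.

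\begin{proposition}\label{p:nice}
There are open sets $B(z_\pm,\e_0)\subset U^\pm\subset B(z_\pm,2\e_0)$ such that, if $h$ is forward and $1,h$ are visits of one pair to $U=U^-\times U^+$, then
\begin{equation}\label{nest}hU^+\subset U^+\quad\text{and}\quad h^{-1}U^-\subset U^-.\end{equation}
\end{proposition}
\begin{proof}
Let $\mathcal F$ be the set of forward $h$ with $\sd(h^{-1}z_-,z_-)<2\e_0+8\e_0\lambda(h)$. Define $U_0=B(z_+,\e_0)$ and
$$U_{n+1}=U_0\cup\bigcup\{hU_n:h\in\mathcal F,\ hU_n\cap U_0\ne\emptyset\}.$$
These sets increase and lie in $B(z_+,2\e_0)$. Let $U^+$ be their union. By construction, $hU^+\subset U^+$ whenever $h\in\mathcal F$ and $hU^+$ meets $U_0$.

We prove by induction on $m+n$ that $hU^+\subset U^+$ whenever $h\in\mathcal F$, $z\in U_m$ and $hz\in U_n$. We may assume $hz\notin U_0$. Then $hz=h'z'$, where $h'\in\mathcal F$, $z'\in U_{n-1}$ and $h'U^+$ meets $U_0$. We may assume $h\ne h'$. The elements $1,h,h'$ are visits of $(z_-,hz)$ to $V$.

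Suppose that $h'$ precedes $h$. Then $g=h'^{-1}h$ is forward and $|h|\ge|g|+L-C$, so $\lambda(h)\le\lambda(g)/2$. Since $h'^{-1}z_-\in V^-$,
$$\sd(g^{-1}z_-,z_-)\le4\e_0\lambda(g)+\sd(h^{-1}z_-,z_-)<2\e_0+8\e_0\lambda(g).$$
So $g\in\mathcal F$. As $gz=z'$, induction gives $gU^+\subset U^+$, whence $hU^+\subset h'U^+\subset U^+$. If $h$ precedes $h'$, the same argument applied to $h^{-1}h'$ gives $h'U^+\subset hU^+$. Then $hU^+$ meets $U_0$, and again $hU^+\subset U^+$.

Construct $U^-$ in the same way, reversing the orientation. If $h$ is as in the statement, then $h^{-1}$ sends a point of $U^-$ into $U^-$. Hence $h\in\mathcal F$, and the first inclusion follows. The second is symmetric.
\end{proof}

From now on, visits are visits to $U$. Let $\cS$ be the set of forward elements satisfying \eqref{nest}. If a visit $h$ precedes a visit $h'$ of the same pair, then $h^{-1}h'\in\cS$. Put
$$\mathcal I=\Big\{a\in\Ga:a^{-1}\in U^-\setminus\bigcup_{s\in\cS}s^{-1}U^-\Big\},\qquad \mathcal T=\Ga\cap U^+\setminus\bigcup_{s\in\cS}sU^+.$$

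\begin{lemma}[Coding]\label{l:code}\leavevmode
\begin{enumerate}
\item $\cS$ is a free semigroup on a countable set $\A$. We identify $\cS\cup\{1\}$ with the set $\A^*$ of words.
\item The map $(a,w,b)\mapsto awb$ is a bijection from $\mathcal I\times\A^*\times\mathcal T$ onto the set of $\ga$ for which $(1,\ga)$ has a visit. The products $w\cdot w'$ and $a\cdot w\cdot b$ are uniformly straight, and elements of $\cS$ are $D_0$-reduced.
\item If $(\ga^-,\ga^+)$ has a visit, then $[\ga]\cap\cS$ consists of the cyclic rotations of one word. This word is a proper power if and only if $\ga$ is.
\item For $\ga\ne1$ there are $a,b\in\Ga$ with $a\ga^+\in U^+$ and $b^{-1}\ga^-\in U^-$. For such $a,b$, we have $a\ga^Nb\in\cS$ for all large $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $s=s_1\cdots s_n$ with $s_i\in\cS$, the partial products are visits of $(z_-,sz_+)$, in order. So $\cS$ is a semigroup, $|s|\ge n$, and the left divisors of $s$ are totally ordered by divisibility. Hence factorization into indecomposable elements exists and is unique.

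(2) Take $a$ and $aw$ to be the first and the last visit of $(1,\ga)$. By \eqref{nest}, being first means $a\in\mathcal I$, and being last means $b\in\mathcal T$. The other assertions hold because visits lie near geodesics and $s^\pm\in V^\pm$ for $s\in\cS$.

(3) After conjugation, $1$ is a visit of the axis. Then so is $\ga$, and $\ga\in\cS$. The same applies to any root of $\ga$.

Now let $s\in[\ga]\cap\cS$, and let $h$ be a visit of $(s^-,s^+)$. Since $U$ is open, for large $n$ it is a visit of $(s^{-n}z_-,s^nz_+)$, lying between the visits $s^{-n}$ and $s^n$. So $h=s^ju$, where $u$ is a possibly empty prefix of $s$. Then $s^+\in uU^+\subset U^+$ and $s^-\in s^{-1}uU^-\subset U^-$, so $1$ is a visit of $(s^-,s^+)$. Consequently any element conjugating $s$ into $\cS$ is a visit, hence of the form $s^ju$, and the conjugate is a rotation of $s$.

(4) The elements $a,b$ exist by minimality of the action on $\partial\Ga$. Put $s_N=a\ga^Nb$. Then $s_Nz_+\to a\ga^+$ and $s_N^{-1}z_-\to b^{-1}\ga^-$. So $1$ and $s_N$ are visits of $(z_-,s_Nz_+)$ for large $N$. They occur in this order because $s_N\to a\ga^+\in V^+$.
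\end{proof}

Choose $g_\pm$ far out on a geodesic from $z_-$ to $z_+$, in the two directions, and put $g=g_-^{-1}g_+$ and $\cN=\cN_g$. Suppose that a geodesic passes within $D_0$ of $1$ and then of $\ga$, and that $\ga=ygz$ is $D_1$-straight. If $g_\pm$ are far enough out, then $yg_-^{-1}$ is a visit of its pair of endpoints, lying well between $1$ and $\ga$. It follows that
\begin{equation}\label{inN}
\begin{minipage}{0.85\textwidth}
$\cN$ contains $\A$, $\mathcal I$, $\mathcal T$, every $\ga$ for which $(1,\ga)$ has no visit, and every $D_0$-reduced element whose axis has no visit.
\end{minipage}
\end{equation}
For the first three sets, use the pairs $(z_-,sz_+)$, $(1,az_+)$ and $(z_-,b)$. For axes we enlarge $D_0$ by a constant, so that the axis also passes near $\ga$.

\subsection*{The measure}
Write $\n(w)$ for the number of letters of a word. On $\A^*$, the defect $\Phi(uw)-\Phi(u)-\Phi(w)$ and the difference $\ell-\Phi$ are bounded. For $\phi$ near $\psi$, Lemma \ref{l:gap} and \eqref{inN} give
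$$z_n(\phi):=\sum_{w\in\A^n}e^{-\phi\Phi(w)}\asymp e^{nP_\A(\phi)},$$
with uniform constants and with $P_\A$ finite and convex. By Lemma \ref{l:code}(2) and \eqref{inN}, $P_\A(\phi)<0$ if and only if $P(\phi)<0$. Since $P(\psi)=0$ and $P(\psi+\epsilon\psi_0)<0$ for $\epsilon>0$, continuity gives $P_\A(\psi)=0$.

Consider the probability on $\A^n$ proportional to $e^{-\psi\Phi}$. The chance of seeing a word $u$ at any given position is $\asymp e^{-\psi\Phi(u)}$. Averaging over positions and passing to a limit, we get a shift-invariant probability $\mu$ on $\A^\Z$ with $\mu[u]\asymp e^{-\psi\Phi(u)}$. In particular, for some $\theta_0>0$,
\begin{equation}\label{qb}
C^{-1}\le\frac{\mu[uw]}{\mu[u]\mu[w]}\le C,\qquad \sum_{w\in\A^n}\mu[w]\,e^{\theta_0\|\Phi(w)\|}\le C^n .
\end{equation}

\section{Summable correlations and the central limit theorem}\label{s:clt}
Let $\omega=(\omega_i)$ have law $\mu$, and let $\sigma$ be the shift. Let $\mu^-$ and $\mu^+$ be the laws of the past $\xi=\omega_{\le0}$ and the future $\eta=\omega_{\ge1}$. By \eqref{qb}, $\mu=\kappa\cdot\mu^-\otimes\mu^+$ with $C^{-1}\le\kappa\le C$.

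For sets $I<J$ of integers, let $\kappa_{I,J}$ be the density of the law of $(\omega_I,\omega_J)$ with respect to the product of its marginals. It obeys the same bounds. Define
$$\varrho(n,N)=\sup\|\kappa_{I,J}-1\|_2,$$
where the norm refers to the product measure. The supremum is over $I<J$ separated by at least $n$ sites and contained in an interval of length $N$. It bounds the correlation between functions of $\omega_I$ and of $\omega_J$.

We have $\varrho(n,\infty)\to0$. Indeed, a tail event $E$ satisfies $\mu(E\cap E')\ge C^{-1}\mu(E)\mu(E')$ for all cylinders $E'$, and hence for $E'=E^c$. So the tail is trivial, and we apply the reverse martingale theorem to $\kappa(\xi,\cdot)$. In particular $\mu$ is ergodic.

Consequently, if $K$ is fixed and $B_1,\dots,B_K$ are intervals separated by large gaps, then for centered functions $f_k(\omega_{B_k})$ and $f$,
\begin{equation}\label{bessel}
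\Big\|\sum f_k\Big\|_2^2\le2\sum\|f_k\|_2^2,\qquad\sum\|\E(f\mid\omega_{B_k})\|_2^2\le2\|f\|_2^2 .
\end{equation}
The second inequality is dual to the first.

\begin{proposition}[Summability]\label{p:sum}
For every $m\geq 1$, we have $\sum_j\varrho(3^j,3^{j+m})<\infty$.
\end{proposition}
\begin{proof}
A cut $i$ of an interval $B$ splits it into $B_{\le i}$ and $B_{>i}$. Let $\E_i$ denote expectation when the coordinates on the two sides of $i$ are made independent, each side keeping its law. A \emph{selector} on $B$ is a family $\pi=(\pi_i)$ of nonnegative functions of $\omega_B$, indexed by the cuts, whose sum $\bar\pi$ satisfies $\E\bar\pi=1$ and $\|\bar\pi\|_2\le2$. Its \emph{value} is
$$V(\pi)=\sum_i\E_i\pi_i\in[C^{-1},C].$$
Let $\Omega(n)$ be the supremum minus the infimum of the values of selectors on an interval of length $n$. The function $\Omega$ is bounded and nondecreasing.

\emph{Step 1: tilting a selector.} Fix $K$, and let $n$ be large in terms of $K$. The constants below do not depend on $K$. Let $I<J$ be intervals realizing $\varrho(3n,N)$. Write $\varrho'=\varrho(n,N)$, and let $\E'$ be expectation for the product of the laws of $\omega_I$ and $\omega_J$. Choose an interval $G$ of length $n$ in the gap, with at least $n$ sites separating it from each of $I$ and $J$. In $G$ choose intervals $B_1,\dots,B_K$ of length $n'=\lfloor n/2K\rfloor$, separated by $n'$ sites.

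Let $\pi$ be a selector of length $n'$, with translates $\pi^k$ on $B_k$. Let $W(\omega_I,\omega_J)\ge1$ satisfy $\E'W^2\le4$, and put $\tilde\pi=\frac WK\sum_k\pi^k$. We claim that
\begin{align}
\sum_i\E\tilde\pi_i&=\E'(W\kappa_{I,J})+O(K^{-1/2}\varrho'),\label{den}\\
\sum_i\E_i\tilde\pi_i&=V(\pi)\,\E'W+O(K^{-1/2}\varrho').\label{num}
\end{align}

By \eqref{bessel}, the function $Y=\frac1K\sum_k\bar\pi^k-1$ of $\omega_G$ is centered with norm $O(K^{-1/2})$. The law of $(\omega_I,\omega_G,\omega_J)$ has density $\kappa_{I,G}\,\kappa_{I\cup G,J}$ with respect to the triple product, and this density is within $C\varrho'$ of $1$ in $L^2$. As $WY$ has mean zero for the triple product, $\E(WY)=O(K^{-1/2}\varrho')$. This is \eqref{den}.

Next let $i$ be a cut of $B=B_k$. Under $\E_i$, the law of $(\omega_I,\omega_B,\omega_J)$ has density $\kappa_{I,B_{\le i}}\,\kappa_{B_{>i},J}$ with respect to the product of its three marginals. So $\sum_i\E_i(W\pi_i^k)$ differs from $V(\pi)\E'W$ by at most a constant times the integral of
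$$W\,\bar\pi^k\max_i\big(|\kappa_{I,B_{\le i}}-1|+|\kappa_{B_{>i},J}-1|\big)$$
against the product of the $\mu$-laws of $\omega_I,\omega_B,\omega_J$. For fixed $\omega_I$, the functions $\kappa_{I,B_{\le i}}$ form a martingale in $i$, and similarly on the right. By the inequalities of Cauchy--Schwarz and Doob, the integral is at most
$$C\big(\|\kappa_{I,B_k}-1\|_2+\|\kappa_{B_k,J}-1\|_2\big).$$
Finally $\kappa_{I,B_k}=\E(\kappa_{I,G}\mid\omega_{B_k})$ for fixed $\omega_I$, and similarly on the right. By \eqref{bessel}, the average of these bounds over $k$ is $O(K^{-1/2}\varrho')$. This proves \eqref{num}.

\emph{Step 2: the gain.} The mass $\sum_i\E\tilde\pi_i$ is at least $1$. Divide $\tilde\pi$ by this mass; the sum of the resulting family has $L^2$ norm at most $C$. Now average $K_0$ translates separated by $N$ sites, where $K_0$ is a large constant. By \eqref{bessel}, we obtain a selector on an interval of length $2K_0N$, with value
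$$V(\pi)\,\frac{\E'W}{\E'(W\kappa_{I,J})}+O(K^{-1/2}\varrho').$$
Take $W=1+z/\|z\|_2$, or $W=1$ if $z=0$. For $z=(1-\kappa_{I,J})_+$, the fraction is at least $1+c\|z\|_2$. For $z=(\kappa_{I,J}-1)_+$, it is at most $1-c\|z\|_2$. Applying these choices to nearly maximal and nearly minimal selectors respectively, we get
$$\Omega(2K_0N)-\Omega(n')\ge c\,\varrho(3n,N)-CK^{-1/2}\varrho(n,N).$$

\emph{Step 3: telescoping.} Fix $K$ with $CK^{-1/2}\le c/2$, and put $a(j,m)=\varrho(3^j,3^{j+m})$. There are $j_0,m_0$ such that, for $j\ge j_0$ and all $m$,
$$a(j+1,m)\le\tfrac12a(j,m+1)+C\big(\Omega(3^{j+m+m_0})-\Omega(3^{j-m_0})\big).$$
So $s_M(m)=\sum_{j\le M}a(j,m)$ satisfies $s_M(m)\le\frac12s_M(m+1)+Cm$. For fixed $M$, the numbers $s_M(m)$ are bounded in $m$. Iterating gives $s_M(m)\le C'm$, uniformly in $M$.
\end{proof}

\begin{lemma}\label{l:var}
Let $q$ be a linear form applied to $\Phi$, and put $S_n=q(\omega_1\cdots\omega_n)$. Then $\E S_n=nv+O(1)$ for some $v$, the ratio $\operatorname{Var}(S_n)/n$ converges, and $\|S_n-nv\|_4=O(\sqrt n)$. If the limit is zero, then $q(u)-\n(u)v$ is bounded on $\A^*$.
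\end{lemma}
\begin{proof}
The first assertion holds because $\E S_n$ is additive up to a bounded error. Subtracting $\n(\cdot)v$, we assume $v=0$. Let $\sigma_n^2=\operatorname{Var}S_n$. Inserting a fixed large gap between two blocks shows that for each $\epsilon>0$,
\begin{equation}\label{pyth}
\big|\sigma_{m+n}-(\sigma_m^2+\sigma_n^2)^{1/2}\big|\le\epsilon(\sigma_m+\sigma_n)+C_\epsilon.
\end{equation}

Suppose that $\sigma_n$ is unbounded. By \eqref{pyth}, we can choose $n_0$ so that $n_k=2^kn_0$ and $s_k=\sigma_{n_k}$ satisfy $s_{k+1}\ge1.3\,s_k$ for all $k$. Cut each half of an interval of length $n_{k+1}$ into pieces of lengths $n_0,n_0,n_1,\dots,n_{k-1}$, starting from the center. This changes $S_{n_{k+1}}$ by $O(k)$. Apart from the innermost pair, two pieces on opposite sides with lengths $n_l\ge n_{l'}$ have covariance at most $\varrho(n_l,4n_l)s_ls_{l'}$ in absolute value. Therefore, for $k\ge1$,
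$$|s_{k+1}^2-2s_k^2|\le Cks_k+C\sum_{l<k}\varrho(n_l,4n_l)s_l^2 .$$
After division by $s_k^2$, the right side is summable in $k$ by Proposition \ref{p:sum}. So $s_k^2/n_k$ has a finite positive limit. For general $n$, expand $\lfloor n/n_0\rfloor$ in base two. Apply \eqref{pyth} to the $t$ leading terms; the rest has standard deviation $O(2^{-t/2}\sqrt n+1)$. Thus $\sigma_n^2/n$ has the same limit.

Suppose instead that $\sigma_n$ is bounded. Given a word $u$, consider $M=\lceil1/\mu[u]\rceil$ consecutive blocks of length $\n(u)$. Let $E_j$ be the event that the $j$th block is $u$, and that $|q|\le C_1$ on the part before it and on the part after it. For a large constant $C_1$, \eqref{qb} gives $\mu(E_j)\ge c\mu[u]$, and $\mu(E_i\cap E_j)\le C\mu[u]^2$ for $i\ne j$. By the second moment method, $\mu(\bigcup E_j)\ge c$. On this union $|S_{M\n(u)}|\ge|q(u)|-C$. Hence $q(u)$ is bounded.

Finally put $m_n=\|S_n-\E S_n\|_4$. Expanding a fourth power and using \eqref{qb} for the mixed terms gives
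$$(m_{2n}-C)_+^4\le2m_n^4+Cm_n^3\sigma_n+C\sigma_n^4 .$$
So $m_{2n}^4\le3m_n^4+Cn^2$. This gives $m_n=O(\sqrt n)$ for powers of two, and then for all $n$.
\end{proof}

Let $w^\tau=\omega_1\cdots\omega_N$, where $N$ is independent of $\omega$ and Poisson with mean $\tau$. The \emph{$k$-ends} of a word are its first $k$ and its last $k$ letters; for a shorter word, each is the whole word. Put $\sv=\lim\E\Phi(\omega_1\cdots\omega_n)/n$.

\begin{proposition}\label{p:clt}
As $\tau\to\infty$, the vector $(\Phi(w^\tau)-\tau\sv)/\sqrt\tau$ has bounded second moment and converges in law to a nondegenerate centered Gaussian. For fixed $k$, this vector and the two $k$-ends of $w^\tau$ are asymptotically independent. Moreover $\br$ is a positive multiple of $\sv$.
\end{proposition}
\begin{proof}
Divide $[1,n]$ into $K$ equal blocks, separated from each other and from both ends by about $n^{1/4}$ sites. The gaps contribute $o(\sqrt n)$. The blocks and the $k$-ends are asymptotically independent in total variation. Letting $K\to\infty$ slowly, Lemma \ref{l:var} and Lyapunov's theorem give the central limit theorem for fixed lengths, with some covariance form $\Sigma_0$. The Poisson length adds an independent Gaussian, so the limit has covariance $\Sigma(t)=\Sigma_0(t)+(t\cdot\sv)^2$. If $\Sigma(t)=0$, then $t\cdot\Phi$ is bounded on $\cS$ by Lemma \ref{l:var}. Lemma \ref{l:code}(4) then gives $t\cdot\ell=0$ on $\Ga$, so $t=0$.

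By properness $\sv\ne0$. Let $\phi(\sv)>0$, fix $K$, and put $n=\lceil K/\epsilon\rceil$. As $\epsilon\to0$,
$$z_n(\psi+\epsilon\phi)\le C\,\E e^{-\epsilon\phi\Phi(\omega_1\cdots\omega_n)}\longrightarrow Ce^{-K\phi(\sv)}.$$
Here uniform integrability follows from \eqref{qb} and Jensen's inequality. For large $K$ and small $\epsilon$, this forces $P_\A(\psi+\epsilon\phi)<0$. So $\psi+\epsilon\phi\in\mathcal D$, and $\phi(\br)\ge0$ by \eqref{crit}. Since $\phi$ was arbitrary, $\br\in\R_{>0}\sv$.
\end{proof}

We write $\mathfrak g$ for the density of the limiting Gaussian.

\section{A closing lemma}\label{s:close}
For $q:\A^*\to\R$, put $\Delta q(u,w)=q(uw)-q(u)-q(w)$. Let $\xi_m$ be the last $m$ letters of $\xi$, and $\eta_n$ the first $n$ letters of $\eta$. Call $q$ \emph{tame} if there is a function $\Delta_\infty q\in L^\infty(\mu^-\otimes\mu^+)$ such that
\begin{enumerate}
\item[(T1)] $\Delta q(\xi_m,\eta_n)\to\Delta_\infty q(\xi,\eta)$ in $L^1$ as $m,n\to\infty$;
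\item[(T2)] $\operatorname{ess\,inf}\Delta_\infty q\le\Delta q(u,w)\le\operatorname{ess\,sup}\Delta_\infty q$ for all nonempty $u,w$.
\end{enumerate}
The point is that (T2) holds for \emph{all} words. The function $\log\mu[\,\cdot\,]$ is tame with limit $\log\kappa$, since $\mu[uw]/\mu[u]\mu[w]$ is an average of $\kappa$ over a cylinder. Its period is $-\psi\ell$.

\begin{lemma}\label{l:tame}
There is $Q:\A^*\to\R^d$ with tame coordinates such that $Q-\Phi$ is bounded. For each word $u$, the functions $\Delta Q(u,\eta_n)$ converge in $L^1(\mu^+)$ to a limit $\Delta Q(u,\eta)$.
\end{lemma}
\begin{proof}
Let $q_0$ be a coordinate of $\Phi$. All integrals in this proof are against $\mu^-\otimes\mu^+$. Let $\operatorname{Lim}$ denote the limit of averages over $1\le m,n\le N$, along a subsequence of $N$ chosen so that the following exist:
$$F_0=\operatorname{Lim}\Delta q_0(\xi_m,\eta_n)\ \text{ (weak-$*$ in $L^\infty$)},\qquad q(w)=\operatorname{Lim}\iint\big(q_0(\xi_mw\eta_n)-q_0(\xi_m\eta_n)\big).$$
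Then $q-q_0$ is bounded. By \eqref{qb}, the law of $(\xi u,w\eta)$ is comparable, with uniform constants, to $\mu^-\otimes\mu^+$ conditioned on the cylinder $[u]\times[w]$. Since $\operatorname{Lim}$ is unaffected by shifting the indices,
$$G(u,w):=\iint F_0(\xi u,w\eta)=\operatorname{Lim}\iint\Delta q_0(\xi_mu,w\eta_n).$$
Expanding gives $\Delta q(u,w)=G(u,w)-G(u,\emptyset)-G(\emptyset,w)+G(\emptyset,\emptyset)$. Thus
$$\Delta q(u,w)=\iint F(\xi u,w\eta),\qquad F=F_0-\int F_0\,d\mu^+-\int F_0\,d\mu^-+\iint F_0 .$$
This gives (T2) with $\Delta_\infty q=F$. Approximating $F$ in $L^1$ by functions of finitely many letters, and using the comparison above, gives (T1). The same argument for $\eta\mapsto\int F(\xi u,\eta)\,d\mu^-(\xi)$ gives the last assertion.
\end{proof}

Let $\Delta_kq(u,w)$ be the value of $\Delta q$ on the last $k$ letters of $u$ and the first $k$ letters of $w$. Write $\ell_q(w)=\lim q(w^n)/n$.

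\begin{proposition}[Closing lemma]\label{p:close}
If $q$ is tame, there are uniformly bounded functions $e_k\ge0$ such that, for all words $w_1,w_2,w_3$ and with $w_4=w_1$,
$$\Big|\ell_q(w_1w_2w_3)-\sum_{j=1}^3\big(q(w_j)+\Delta_kq(w_j,w_{j+1})\big)\Big|\le\sum_{j=1}^3e_k(w_j,w_{j+1}),$$
and such that, for independent $\mu$-random words $u,w$ of lengths $m,n$,
$$\lim_{k\to\infty}\limsup_{m,n\to\infty}\E e_k(u,w)=0 .$$
\end{proposition}
\begin{proof}
If $u$ or $w$ has fewer than $4k$ letters, let $e_k(u,w)$ be a large constant. Otherwise, split each word as $u=u'u''$ at a cut which maximizes $\Delta q(u',u'')$ among the $k$ central cuts. Put $S=\operatorname{ess\,sup}\Delta_\infty q$. By (T2), $q+S$ is subadditive. Since $\ell_q$ is invariant under rotation,
\begin{align*}
\ell_q(w_1w_2w_3)&\le\sum_j\big(q(w_j''w_{j+1}')+S\big)\\
&=\sum_j\big(q(w_j)+\Delta q(w_j'',w_{j+1}')+S-\Delta q(w_j',w_j'')\big).
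\end{align*}
So the upper bound holds with the error
$$|\Delta q(u'',w')-\Delta_kq(u,w)|+S-\Delta q(u',u'').$$
For fixed $k$ there are only $k^2$ possible pairs of cuts. By (T1), the upper limit of the expected error is therefore at most
$$\|\Delta_\infty q-\Delta q(\xi_k,\eta_k)\|_1+\E\big(S-\max_{0\le i<k}\Delta_\infty q\circ\sigma^i\big).$$
This tends to zero as $k\to\infty$, by (T1) and ergodicity. Apply the same argument to $-q$, and add the two errors.
\end{proof}

\section{The local limit theorem}\label{s:llt}
For a set $E\subset\A^{2k_1}$, say that a word has \emph{type} $E$ if its last $k_1$ letters, followed by its first $k_1$ letters, form an element of $E$. Write $\mu(E)$ for the measure of the corresponding cylinder set, and define
$$\nu^E_\tau=\sum_{n\ge1}e^{-\tau}\frac{\tau^n}{n!}\sum_{w\in\A^n\text{ of type }E}e^{-\psi\ell(w)}\,\delta_{\ell(w)} .$$
We write $\nu_\tau$ when there is no restriction.

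\begin{theorem}\label{t:llt}
There is a closed cocompact subgroup $\sH<\R^d$ such that for $f\in C_c(\R^d)$, uniformly in $x\in\R^d$ as $\tau\to\infty$,
$$\tau^{d/2}\int f(y-x)\,d\nu_\tau^E(y)=\mu(E)\,\mathfrak g\Big(\frac{x-\tau\sv}{\sqrt\tau}\Big)\int_\sH f(y-x)\,dm(y)+o(1).$$
\end{theorem}

The proof rests on estimates for
$$\theta_{\tau,k}(t)=\E\,\big|\E\big(e^{it\cdot Q(w^\tau)}\mid\text{$k$-ends of }w^\tau\big)\big|.$$

\subsection*{Small frequencies and anti-concentration}
\begin{lemma}\label{l:small}
For each $\epsilon>0$ there are $a\in(0,1)$ and $R>0$ such that, for every $k\ge0$ and all $\tau$ large in terms of $k$, we have $\theta_{\tau,k}(t)\le\epsilon$ whenever $R/\sqrt\tau\le\|t\|\le a$.
\end{lemma}
\begin{proof}
Put $\tau'=R^2/(3\|t\|^2)\le\tau/3$. Write $w^\tau=w_0w'w''$, with independent Poisson lengths of means $(\tau-\tau')/2$, $\tau'$ and $(\tau-\tau')/2$. Delete $n$ letters at each end of $w'$ to get a word $u$. Both $Q(w^\tau)-Q(w_0)-Q(u)-Q(w'')$ and $Q(w')-Q(u)$ have $L^1$ norm $O(n)$. The word $u$ is nearly independent of $(w_0,w'')$, and this pair determines the $k$-ends with probability $1-o(1)$. Hence
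$$\theta_{\tau,k}(t)\le|\E e^{it\cdot Q(w^{\tau'})}|+C\big(\varrho(n,\infty)+n\|t\|+\mathbb P(\n(w')<2n)\big)+o(1).$$
As $a\to0$ we have $\tau'\to\infty$, and the upper limit of the first term is at most $e^{-cR^2}$ by Proposition \ref{p:clt}. Choose $n$ and $R$ large, and then $a$ small.
\end{proof}

\begin{lemma}\label{l:anti}
For $\tau\ge1$, we have $\sup_x\mathbb P(\|Q(w^\tau)-x\|\le1)\le C\tau^{-d/2}$. Moreover $\int_{\|t\|\le M}\theta_{\tau,k}(t)^2\,dt=O(\tau^{-d/2})$ for fixed $k$ and $M$.
\end{lemma}
\begin{proof}
We use Esseen's inequalities \cite{Ess}: for any probability $\nu$ on $\R^d$ and any $a>0$,
$$c\,a^{-d}\int_{\|t\|\le a}|\hat\nu|^2\le\sup_x\nu(B(x,1/a))\le C\,a^{-d}\int_{\|t\|\le a}|\hat\nu|,$$
with constants depending only on $d$. Take $a,R$ from Lemma \ref{l:small}, and put $\Theta(\tau)=\sup_x\mathbb P(\|Q(w^\tau)-x\|\le1/a)$. By \eqref{qb}, the law of $w^{3\tau}$ is dominated by a constant times that of a concatenation of three independent copies of $w^\tau$. So for large $\tau$,
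$$\Theta(3\tau)\le Ca^{-d}\int_{\|t\|\le a}\theta_{\tau,0}^3\le C\epsilon\,\Theta(\tau)+C(R/a)^d\tau^{-d/2},$$
with $C$ independent of $\epsilon$. Choosing $C\epsilon3^{d/2}\le1/2$ shows that $\tau^{d/2}\Theta(\tau)$ is bounded.

For the second assertion, split $w^\tau$ into three Poisson pieces of equal mean. Given the outer pieces, the law of the middle one is at most a constant times its unconditional law. So the conditional law of $Q(w^\tau)$ satisfies the first bound, and we apply Esseen's lower inequality to it. The outer pieces determine the $k$-ends outside an event of exponentially small probability.
\end{proof}

\subsection*{The arithmetic subgroup}
Put $\varphi(\eta)=Q(\eta_1)+\Delta Q(\eta_1,\sigma\eta)$. This is the limit in probability of $Q(\omega_1\cdots\omega_n)-Q(\omega_2\cdots\omega_n)$. Let $\Lambda$ be the group of $t\in\R^d$ for which
\begin{equation}\label{cob}A=e^{it\cdot\varphi}\,A\circ\sigma\quad\text{$\mu^+$-almost everywhere}\end{equation}
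has a measurable solution of modulus one. Define $\sH=\{y:t\cdot y\in2\pi\Z\text{ for all }t\in\Lambda\}$.

\begin{lemma}\label{l:arith}\leavevmode
\begin{enumerate}
\item If $t\in\Lambda$, there are functions $A(\eta)$ and $B(\xi)$ of modulus one such that $e^{it\cdot\Delta_\infty Q(\xi,\eta)}=B(\xi)\overline{A(\eta)}$ and
$$e^{it\cdot Q(\omega_1\cdots\omega_n)}-A(\omega_{\ge1})\overline{B(\omega_{\le n})}\to0\quad\text{in }L^1(\mu).$$
\item $\Lambda$ is discrete, so $\sH$ is cocompact.
\item If $t_\tau$ is bounded and $\sqrt\tau\operatorname{dist}(t_\tau,\Lambda)\to\infty$, then $\theta_{\tau,k}(t_\tau)\to0$ for each $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Iterating \eqref{cob} gives $A(u\eta)=e^{it\cdot(Q(u)+\Delta Q(u,\eta))}A(\eta)$. Take $u=\xi_n$. By (T1),
$$A(\eta)e^{it\cdot\Delta_\infty Q(\xi,\eta)}-A(\xi_n\eta)e^{-it\cdot Q(\xi_n)}\to0\quad\text{in }L^1(\mu).$$
By stationarity, $A(\xi_n\eta)$ is within $o(1)$ in $L^1$ of a function of $\xi_n$. So the first term is a function $B$ of $\xi$ alone, and both assertions follow.

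(2) By (1), $\lim_k\liminf_\tau\theta_{\tau,k}(t)=1$ for $t\in\Lambda$. Lemma \ref{l:small} with $\epsilon=1/2$ excludes $0<\|t\|\le a$.

(3) We may assume $t_\tau\to t$. Suppose $t\in\Lambda$. By (1), for each $\epsilon>0$ there is $k'\ge k$ with $\theta_{\tau,k}(t_\tau)\le\theta_{\tau,k'}(t_\tau-t)+\epsilon$ for large $\tau$. Now apply Lemma \ref{l:small}.

Suppose $t\notin\Lambda$. Let $b$ be the indicator that a word ends with a given word of length $k$, and put
$$A_\tau(\eta)=\sum_ne^{-\tau}\frac{\tau^n}{n!}\,e^{it_\tau\cdot Q(\eta_n)}\,b(\eta_n).$$
The laws of $N$ and $N+1$ merge in total variation as $\tau\to\infty$. Hence $\|A_\tau-e^{it\cdot\varphi}A_\tau\circ\sigma\|_1\to0$. Every weak limit point of $A_\tau$ therefore solves \eqref{cob}. Its modulus is constant by ergodicity, so it is zero. Testing against cylinders shows that each pair of ends contributes $o(1)$ to $\theta_{\tau,k}(t_\tau)$. We conclude by dominated convergence, using \eqref{qb}.
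\end{proof}

\subsection*{Proof of Theorem \ref{t:llt}}
By Lemma \ref{l:anti}, the left side is bounded by $C\sup_y(1+\|y\|)^{d+1}|f(y)|$, and so is the main term. So we may assume that $f$ is a Schwartz function and that $\hat f(t)=\int f(y)e^{-it\cdot y}dy$ has compact support.

Let $w_1,w_2,w_3$ be independent copies of $w^{\tau/3}$, and put $w=w_1w_2w_3$. Up to an exponentially small error,
$$\int f(y-x)\,d\nu^E_\tau(y)=\E\big(1_E\,W f(\ell(w)-x)\big),\qquad W=\frac{e^{-\psi\ell(w)}}{\mu[w_1]\mu[w_2]\mu[w_3]},$$
where $1_E$ depends on the end of $w_3$ and the beginning of $w_1$. For $k\ge k_1$, define
$$W_k=\exp\sum_j\Delta_k\log\mu\,(w_j,w_{j+1}),\qquad\ell_k=\sum_j\big(Q(w_j)+\Delta_kQ(w_j,w_{j+1})\big).$$
Apply Proposition \ref{p:close} to $\log\mu$ and to the coordinates of $Q$, and let $e_k$ be the sum of the errors. Then
$$|Wf(\ell(w)-x)-W_kf(\ell_k-x)|\le C\sum_je_k(w_j,w_{j+1})\Big(1+\Big\|\sum_iQ(w_i)-x\Big\|\Big)^{-d-1}.$$
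Each $e_k(w_j,w_{j+1})$ is independent of the remaining block. Integrating over that block first and using Lemma \ref{l:anti}, we bound the expectation by $C\tau^{-d/2}\,\E e_k(w_1,w_2)$. This is negligible if $\tau\to\infty$ and then $k\to\infty$.

It remains to evaluate, for fixed $k$,
$$(2\pi)^{-d}\int\hat f(t)e^{-it\cdot x}\chi(t)\,dt,\qquad\chi(t)=\E\big(1_EW_ke^{it\cdot\ell_k}\big).$$
Conditioning on the $k$-ends of the three blocks gives $|\chi|\le C\theta_{\tau/3,k}^3$. Consider the range $\operatorname{dist}(t,\Lambda)\ge R/\sqrt\tau$. Bound one factor by Lemma \ref{l:arith}(3) and integrate the other two by Lemma \ref{l:anti}. The contribution of this range, multiplied by $\tau^{d/2}$, tends to zero as $\tau\to\infty$ and then $R\to\infty$.

For $t_0\in\Lambda$, Lemma \ref{l:arith}(1) and Proposition \ref{p:clt} give
$$\chi(t_0+s/\sqrt\tau)\,e^{-i\sqrt\tau\,s\cdot\sv}\longrightarrow c_k(t_0)\,e^{-\Sigma(s)/2}.$$
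Here $c_k(t_0)$ is a product of three integrals, one for each junction, of
$$e^{\Delta\log\mu(\xi_k,\eta_k)+it_0\cdot\Delta Q(\xi_k,\eta_k)}\,\overline{B(\xi)}A(\eta)\,d\mu^-(\xi)\,d\mu^+(\eta),$$
and one of the three is restricted to $E$. As $k\to\infty$, the integrand tends to $\kappa$ in $L^1$. So $c_k(t_0)\to\mu(E)$. Only finitely many $t_0$ contribute. Letting $\tau$, $R$ and $k$ tend to infinity in this order, we obtain
$$\tau^{d/2}\int f(y-x)\,d\nu_\tau^E(y)=\mu(E)\,\mathfrak g\Big(\frac{x-\tau\sv}{\sqrt\tau}\Big)\sum_{t_0\in\Lambda}\hat f(t_0)e^{-it_0\cdot x}+o(1),$$
uniformly in $x$. Poisson summation completes the proof.\qed

\section{Multiple correlations}\label{s:count}
Theorem \ref{t:main} is unaffected by rescaling $\br$, so we assume $\br=\sv$. Put $c_0=\int_\R\mathfrak g(s\sv)\,ds$.

\begin{lemma}\label{l:green}
We have $\int_0^\infty\nu_\tau(B(x,1))\,d\tau\le C(1+\|x\|)^{-(d-1)/2}$. For $j\in\{0,1\}$ and $f\in C_c(\R^d)$,
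$$\int_0^\infty\!\!\int f(y-T\sv)\,d\nu^E_\tau(y)\,\frac{d\tau}{\tau^j}=\frac{c_0}{T^{j+(d-1)/2}}\Big(\mu(E)\int_\sH f(y-T\sv)\,dm(y)+o(1)\Big).$$
\end{lemma}
\begin{proof}
By \eqref{qb}, $\nu_\tau(B(x,1))\le C\tau e^{C\tau-\theta_0\|x\|}$. This disposes of $\tau\le1$ and of $\tau\le\epsilon\|x\|$ for a small fixed $\epsilon$. For $\tau\ge1$, split $w^\tau$ into two Poisson halves. Apply Chebyshev's inequality to a half which deviates from its mean, and Lemma \ref{l:anti} to the other. This gives
$$\nu_\tau(B(x,1))\le C\tau^{-d/2}\min\big(1,\ \tau/\|x-\tau\sv\|^2\big).$$
Integration yields the first assertion. It also shows that the range $|\tau-T|\ge R\sqrt T$ contributes $O(T^{-j-(d-1)/2}(R^{-1}+T^{-1/2}))$ to the second. In the remaining range, apply Theorem \ref{t:llt} with $\tau=T-s\sqrt T$, and let $R\to\infty$.
\end{proof}

\subsection*{Proof of Theorem \ref{t:main}(1)}
Since $\int_0^\infty e^{-\tau}\frac{\tau^n}{n!}\frac{d\tau}\tau=\frac1n$, we have
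$$\sum_{w\in\cS}\frac{f(\ell(w)-T\sv)}{\n(w)}=e^{\delta T}\int_0^\infty\!\!\int(fe^\psi)(y-T\sv)\,d\nu_\tau(y)\,\frac{d\tau}\tau .$$
By Lemma \ref{l:code}(3), a primitive class whose axis has a visit is counted exactly once on the left. All other classes and words are represented by $D_0$-reduced elements which lie in $\cN$ or are proper powers. Those which contribute have $|\ga|\asymp T$ and $\psi\Phi(\ga)=\delta T+O(1)$, by \eqref{red}.

By Lemma \ref{l:gap}, $O(e^{(\delta-\epsilon)T})$ of them lie in $\cN$, for some $\epsilon>0$. If $\ga=\ga_0^k$ with $k\ge2$, then $\ga_0$ is $D_0$-reduced, $|\ga_0|$ and $k$ are $O(T)$, and $\psi\Phi(\ga_0)\le\delta T/2+O(1)$. By \eqref{crit}, there are $O(T^2e^{\delta T/2})$ such elements. Lemma \ref{l:green} now gives (1), with $c=c_0$.\qed

\subsection*{Proof of Theorem \ref{t:main}(2)}
Lemma \ref{l:green} with $j=0$ gives the lower bound for large $R$, already for $\ga\in\cS$. Elements for which $(1,\ga)$ has no visit lie in $\cN$ and are negligible. Write the others as $awb$, by Lemma \ref{l:code}(2). By the first assertion of Lemma \ref{l:green}, a fixed pair $(a,b)$ contributes at most
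$$C\,e^{-\psi\Phi(a)-\psi\Phi(b)}(1+|a|+|b|)^{(d-1)/2}\,\frac{e^{\delta T}}{T^{(d-1)/2}} .$$
These bounds are summable over $(a,b)$, by \eqref{inN} and Lemma \ref{l:gap}. This proves the upper bound.

Now assume \eqref{walters} and $\sH=\R^d$. Fix $(a,b)$. If $w$ has at least $2k$ letters, beginning with $u\in\A^k$ and ending with $u'\in\A^k$, then \eqref{walters} gives
$$\Phi(awb)-\ell(w)=\Phi(au)+\Phi(u'b)-\Phi(u'u)+o(1)\quad\text{as }k\to\infty,$$
uniformly in $w$. So this bounded difference is uniformly approximated by functions of the ends of $w$, which converge to a function $G_{a,b}$ on $\A^\Z$. Partition the words into finitely many types on which it is nearly constant, and apply Lemma \ref{l:green} to each type. The pair $(a,b)$ contributes the asserted asymptotic with $\int e^{-\psi G_{a,b}}\,d\mu>0$ in place of $c'$. Sum over $(a,b)$ by dominated convergence.\qed

\subsection*{Identifying the arithmetic subgroup}
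The second half of the next proof uses Otal's formula for cross-ratios \cite{Ota}, which we derive.

\begin{proposition}\label{p:id}
Let $t\in\Lambda$, and suppose that $q=t\cdot\Phi$ has the Walters property. Then its period $\ell_q=t\cdot\ell$ takes values in $2\pi\Z$ on $\Ga$. If also $\partial\Ga$ is connected and $\ell_q(\ga^{-1})=\ell_q(\ga)$ for all $\ga$, then $t=0$.
\end{proposition}
\begin{proof}
Put $X(a,a';b,b')=q(a^{-1}b)+q(a'^{-1}b')-q(a^{-1}b')-q(a'^{-1}b)$. By \eqref{walters}, $X\to0$ when $b,b'$ approach one boundary point from which $a,a'$ stay away, and similarly with the pairs exchanged. Since $X$ is additive in each pair, it extends continuously to the quadruples in $\overline\Ga$ whose two pairs share no boundary point. Likewise $\beta(g,\zeta)=\lim_{b\to\zeta}(q(gb)-q(b))$ is a continuous cocycle on $\partial\Ga$, with
$$\beta(g,\zeta)-\beta(g,\zeta')=X(g^{-1},1;\zeta,\zeta'),\qquad\beta(\ga,\ga^+)=\ell_q(\ga).$$

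Fix $\ga\ne1$, and take $s_N=a\ga^Nb\in\cS$ as in Lemma \ref{l:code}(4). For $w\in\cS$, the element $s_Nw$ is conjugate to $y_N=\ga^Nbwa$. Uniformly in $w$, the points $y_N^+$ tend to $\ga^+$, while $y_N^{-1}$ stays away from $\ga^+$. Hence, uniformly in $w$,
$$\ell_q(s_{N+1}w)-\ell_q(s_Nw)=\beta(\ga,\ga^{-1}y_{N+1}^+)+X(y_N^{-1},1;y_{N+1}^+,y_N^+)\longrightarrow\ell_q(\ga).$$
On the other hand, Proposition \ref{p:close} and Lemma \ref{l:arith}(1) show that $e^{i\ell_q(\omega_1\cdots\omega_n)}\to1$ in probability, because the factors $A$ and $B$ cancel at the three junctions. So for fixed $N$ and most long words $w$, both $\ell_q(s_Nw)$ and $\ell_q(s_{N+1}w)$ are close to $2\pi\Z$. Therefore $\ell_q(\ga)\in2\pi\Z$.

If $x,y\in\Ga$ have disjoint pairs of fixed points, the cocycle identity gives
$$X(y^-,x^-;x^+,y^+)=\lim_n\big(\ell_q(x^ny^n)-\ell_q(x^n)-\ell_q(y^n)\big)\in2\pi\Z .$$
Pairs of fixed points are dense, so $X$ is $2\pi\Z$-valued on boundary quadruples. Thus, for fixed $\zeta_0$, the function $u(\zeta)=X(\ga^-,\ga^+;\zeta,\zeta_0)$ is locally constant on $\partial\Ga\setminus\{\ga^\pm\}$. The cocycle identity also gives
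$$u(\ga\zeta)-u(\zeta)=\lim_n\big(\beta(\ga,\ga^n\zeta)-\beta(\ga,\ga^{-n}\zeta)\big)=\ell_q(\ga)+\ell_q(\ga^{-1})=2\ell_q(\ga).$$
The group $\langle\ga\rangle$ acts cocompactly on $\partial\Ga\setminus\{\ga^\pm\}$. If $\ell_q(\ga)\ne0$, then $u$ is proper, and its level sets are compact and open in $\partial\Ga$. This contradicts connectedness. So $t\cdot\ell=0$, and $t=0$.
\end{proof}

\subsection*{Proof of Theorem \ref{t:main}(3)}
Let $\sH'$ be the closed subgroup generated by $\ell(\Ga)$. It is cocompact. Choose $T_n\to\infty$ with $T_n\br\to0$ modulo both $\sH$ and $\sH'$. If $y\in\sH\setminus\sH'$, then (1) fails along $T_n$ for a bump function near $y$. So $\sH\subset\sH'$. The other assertions follow from Proposition \ref{p:id}, since a one-ended hyperbolic group has connected boundary.\qed

\subsection*{Proof of Theorem \ref{t:cat}}
By Theorem \ref{t:main}, it suffices to check \eqref{walters} for $\ga\mapsto d_X(o,\ga o)$ when $X$ is CAT(0). Suppose that geodesics $[x,z]$ and $[x',z']$ contain segments $[p,q]$ and $[p',q']$ of length $R$, with $d_X(p,p')\le D$ and $d_X(q,q')\le D$. The CAT(0) quadrilateral inequality gives
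$$d_X(p,q')^2+d_X(p',q)^2\le2R^2+2D^2 .$$
Hence $d_X(x,z')+d_X(x',z)\le d_X(x,z)+d_X(x',z')+D^2/R$. For a straight product, the four geodesics occurring in \eqref{walters} stay uniformly close along a length comparable to $|y|$. Applying the inequality in both directions bounds the left side of \eqref{walters} by $O(1/|y|)$. So $\sH=\R^d$, and we approximate the indicator of the box by continuous functions.\qed

\subsection*{Proof of Theorem \ref{t:any}}
Let $\Phi$ be the pair of displacement functions, and take $\br=(1,r)\in\operatorname{int}\cL$. For the upper bound, sum Theorem \ref{t:main}(1) over integer times up to $T+1$. For the lower bound, note that $\R^2/\sH$ is compact. So the set of $T'$ for which $T'\br$ lies within a given distance of $\sH$ has bounded gaps. Apply Theorem \ref{t:main}(1) at such a $T'\in[T-C,T-1]$, to a bump function supported near $0$.\qed

\subsection*{Proof of Theorem \ref{t:hom}}
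Take $\Phi(\ga)=(d_X(o,\ga o),q_1(\ga),\dots,q_b(\ga))$ and $\br=(1,0,\dots,0)$. Inversion in $\Ga$ acts on $\Phi$ by the reflection $(s,y)\mapsto(s,-y)$. It follows that $\ell(\Ga)$ spans $\R^{1+b}$ and that $\br$ is interior to $\cL$. The convex set $\mathcal D$ is invariant under the dual reflection, so \eqref{crit} gives $\delta=h_X$. Now (1) follows as in the preceding proof.

For (2), let the $q_i$ be the coordinates of $\pi$. Then $\sH\subset\R\times\Z^b$. Homomorphisms have the Walters property, so Proposition \ref{p:id} shows that $(0,t)\in\Lambda$ only if $t\in2\pi\Z^b$. Hence $\sH$ projects onto $\Z^b$, and each fiber is a coset of a cocompact subgroup of $\R$. The count of classes follows as before. The count of elements follows from Theorem \ref{t:main}(2), since an element with bounded image under $\pi$ is at bounded distance from $\ker\pi$. Thus the Poincar\'e series of $\ker\pi$ at $h_X$ converges or diverges with $\sum_nn^{-b/2}$.\qed

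\end{document}
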